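\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=1.5in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{THM}{Theorem}
\newtheorem{CORO}[THM]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{REM}{Remark}
\newtheorem{DEF}[THM]{Definition}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\G{\mathbb{G}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\bb{\mathfrak{b}}
\def\mm{\mathfrak{m}}
\def\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}
\title[The optimal lower bound for Seshadri constants]{On the optimal lower bound for Seshadri constants at arbitrary points}
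\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$ of dimension $n \geq 2$, and suppose that $\tau L - K_X$ is nef for some $\tau \geq 1$. We prove that at every point $x$ the Seshadri constant satisfies
$1/\eps(L,x) \leq (\tau/(n-1))^{(n-1)/n} + O(\tau^{(n-2)/n})$,
where the implied constant depends only on $n$. Both the exponent and the leading coefficient are optimal in every dimension, even among varieties with Picard group $\Z$. In particular, Seshadri constants on varieties of Picard number one can be arbitrarily small, and we determine the exact rate in terms of $K_X^n$. This extends theorems of Bauer and Szemberg on surfaces, in asymptotic form, to all dimensions.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
All varieties are defined over $\C$. The purpose of this paper is to determine how small the Seshadri constant
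$$\eps(L,x) = \inf_{C \ni x} \frac{L \cdot C}{\mult_x C}$$
of an ample line bundle $L$ on a smooth projective variety $X$ can be, in terms of the size of the canonical class. Here $C$ runs over the irreducible curves through $x$, and $x$ is an \emph{arbitrary} point of $X$. We give a lower bound valid in every dimension (Theorem \ref{th-intro-main}) and examples which attain it asymptotically (Theorem \ref{th-intro-examples}).

Seshadri constants were introduced by Demailly \cite{Demailly} to measure the local positivity of $L$. At very general points they are bounded below in terms of the dimension alone \cite{EL, EKL}. At special points no such bound exists, as shown by examples of Miranda \cite[Example 5.2.1]{Laz}. Those examples are rational surfaces whose Picard numbers tend to infinity.

One is therefore led to ask for \emph{a lower bound at all points in terms of geometric invariants} (see \cite[Question 2.2.1]{Primer}). For surfaces, Bauer \cite{Bauer} gave such a bound in terms of the position of $K_X$ relative to $L$, and Szemberg \cite{Szemberg} gave one in terms of $K_X^2$ when the Picard number is one. In higher dimension, to our knowledge, even the correct order of magnitude was unknown.
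\begin{itemize}
\item We find the best possible bound of Bauer's type in every dimension, up to a term of lower order. For Picard number one this gives an asymptotically optimal answer to the question above.
\item We show that the worst case already occurs when $\Pic(X) = \Z$. Thus small Seshadri constants do not require a large Picard number.
\end{itemize}

The invariant that we use is the following.
\begin{DEF}
Let $X$ be a smooth projective variety, $L$ an ample line bundle and $\tau$ a real number. We say that $(X,L)$ has \emph{canonical slope at most $\tau$} if the class $\tau L - K_X$ is nef.
\end{DEF}

Our main result is:
\begin{THM} \label{th-intro-main}
For every $n \geq 2$ there is an effective constant $A_n$ with the following property. If $\dim(X) = n$ and $(X,L)$ has canonical slope at most $\tau$, where $\tau \geq 1$, then for every $x \in X$ we have:
$$\frac{1}{\eps(L,x)} \leq \Big(\frac{\tau}{n-1}\Big)^{\frac{n-1}{n}} + A_n\, \tau^{\frac{n-2}{n}}.$$
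\end{THM}

In the opposite direction we prove:
\begin{THM} \label{th-intro-examples}
For all integers $n \geq 2$ and $s \geq 2$ there are a smooth projective variety $X$ of dimension $n$, an ample line bundle $L$ and a point $x \in X$ such that:
\begin{itemize}
\item[(1)] $L^n = 1$ and $K_X = \kappa L$, where $\kappa = (s-1)(s+1)^n - s^{n+1} - n$.
\item[(2)] $\eps(L,x) = 1/s^{n-1}$.
\item[(3)] $\Pic(X) = \Z L$, provided that $n \geq 3$ or $s \not\equiv 2 \pmod 5$.
\end{itemize}
\end{THM}

Since $\kappa = (n-1)s^n + O(s^{n-1})$, the two theorems match.
\begin{CORO} \label{cor-intro-sharp}
Fix $n \geq 2$. As $\tau \to \infty$, the supremum of $1/\eps(L,x)$ over all $(X,L,x)$ of dimension $n$ and canonical slope at most $\tau$ equals
$$\Big(\frac{\tau}{n-1}\Big)^{\frac{n-1}{n}} + O\big(\tau^{\frac{n-2}{n}}\big).$$
The same formula holds if we only allow varieties with $\Pic(X) = \Z L$.
\end{CORO}

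\begin{REM}
If the Picard number is larger than one, the canonical slope may be unbounded as $L$ varies on a fixed $X$. So our results do not decide whether the infimum of $\eps(L,x)$ over all $L$ and $x$ is positive on every fixed surface, a question raised in \cite{Demailly, EL}.
\end{REM}

We record two consequences.

\subsubsection*{Varieties of Picard number one}
Suppose $X$ has Picard number one. If $K_X$ is not ample we can take $\tau = 1$, and the Seshadri constants are bounded below in terms of $n$. In the remaining case we obtain a bound which depends on the canonical volume only.

\begin{CORO} \label{cor-intro-rank-one}
Let $X$ be a smooth projective variety of dimension $n \geq 2$ and Picard number one, with $K_X$ ample. Then for every ample $L$ and every $x \in X$ we have:
$$\frac{1}{\eps(L,x)} \leq (n-1)^{-\frac{n-1}{n}} (K_X^n)^{\frac{n-1}{n^2}} + A_n (K_X^n)^{\frac{n-2}{n^2}}.$$
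The first term on the right is optimal.
\end{CORO}

\subsubsection*{Very ampleness}
Fujita's very ampleness conjecture predicts that $K_X + (n+2)L$ is very ample. When $K_X = \tau L$, it says that $jL$ is very ample for $j \geq \tau + n + 2$. We obtain this threshold up to an error which is sublinear in $\tau$.

\begin{CORO} \label{cor-intro-very-ample}
There is a constant $B_n$ such that, in the situation of Theorem \ref{th-intro-main}, the line bundle $jL$ is very ample for all integers $j \geq \tau + B_n \tau^{(n-1)/n}$. The coefficient $1$ in front of $\tau$ cannot be lowered.
\end{CORO}

\begin{REM}
For surfaces, Bauer's bound \cite[Theorem 3.1]{Bauer} reads $\eps(L,x) \geq 2/(1+\sqrt{4\tau+13})$. It contains the case $n=2$ of Theorem \ref{th-intro-main}, and it rests on the adjunction formula for curves on a surface. The surfaces in Theorem \ref{th-intro-examples} have $\kappa = s^2-s-3$, so all of them give equality in Bauer's bound. For $n \geq 3$, the best earlier bounds that we know of are linear in $\tau$. They come from the freeness of adjoint bundles (see \cite{AS, BS, Han}). Even Fujita's freeness conjecture, a proof of which is given in \cite{OpenAI}, yields in this way only $1/\eps(L,x) \leq \tau + n + 2$.
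\end{REM}

\begin{REM}
Szemberg \cite{Szemberg} proved that $1/\eps(L,x) \leq 1 + (K_X^2)^{1/4}$ on surfaces of general type with Picard number one. He showed that equality occurs on a weighted hypersurface with $K_X^2=1$ and $\eps(L,x) = 1/2$. Theorem \ref{th-intro-examples} shows that his bound is also asymptotically sharp as $K_X^2 \to \infty$. He further asked whether some minimal surface has $1/\eps(L,x) > 2 + |K_X^2|^{1/4}$. In Proposition \ref{prop-minimal} we observe that a base change of Miranda's examples gives such surfaces. Hence the assumption on the Picard number in Corollary \ref{cor-intro-rank-one} cannot be dropped.
\end{REM}

\begin{REM}
Several ingredients of the proof are taken from earlier work. The idea of following the base loci of the systems $|kL \otimes \mm_x^m|$ as $k/m$ varies appears in \cite{EKL, Nakamaye}, and the thresholds $\lambda_d$ below are a global variant of the reciprocals of the successive minima of Ambro and Ito \cite{AI}. The sharp coefficient comes from the inequality of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}. The appendix uses the Kawamata--Shokurov method \cite[Chapter 3]{KM}. Our examples are deformations of negative weight in the sense of Pinkham \cite{Pinkham}, and for surfaces we compute their Picard number by Shioda's method of characters \cite{Shioda}.
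\end{REM}

We close with an outline of the argument. Section \ref{sec-prelim} collects the facts that we quote. It also defines the threshold $\lambda_d$ beyond which the sections of $k\lambda L$ vanishing to order $k$ at $x$ have no $d$-dimensional base locus.

Section \ref{sec-stages} bounds these thresholds one dimension at a time, from $d=n$ down to $d=1$. A component of the base locus which survives for a long range of $\lambda$ forces a small log canonical threshold. This is the key lemma, proved in the appendix (Section \ref{sec-appendix}). Such a component therefore has large multiplicity and uses up a definite amount of volume. But vanishing at $x$ uses up at most one unit of volume in total.

In Section \ref{sec-examples} we construct the examples, and Section \ref{sec-surface} treats the points specific to surfaces. The statements above are deduced in Section \ref{sec-optimal}.

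\section{Preliminaries on volumes, log canonical thresholds and base loci} \label{sec-prelim}
In this section $X$ is a smooth projective variety of dimension $n \geq 2$. Subvarieties are closed and irreducible. We write line bundles additively, and we often omit pullbacks in intersection numbers.

\subsection{Volumes}
The volume of a divisor $D$ is $\vol(D) = \limsup_k n!\, h^0(kD)/k^n$. It extends to a continuous homogeneous function of real numerical classes. It is invariant under birational pullback, and it does not decrease when an effective divisor is added (see \cite[Section 2.2.C]{Laz}). We need the following results of Siu and of Fujita (\cite[Example 2.2.33 and Theorem 11.4.11]{Laz}).

\begin{theorem} \label{th-volume}
\textup{(a)} If $P$ and $Q$ are nef $\Q$-divisors, then $\vol(P-Q) \geq P^n - nP^{n-1} \cdot Q$.

\textup{(b)} Let $D$ be a big divisor and let $M_k$ be the free part of $|kD|$ on a resolution of its base ideal. Then $\vol(D) = \limsup_k M_k^n/k^n$.
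\end{theorem}

The number $M_k^n/k^n$ does not decrease when $k$ is replaced by a multiple. So in (b) we may restrict to sufficiently divisible $k$, and $D$ may be a $\Q$-divisor.

\subsection{Log canonical thresholds}
Let $\bb \subset \O_X$ be a nonzero ideal with zero set $Z(\bb)$. Take a log resolution $\mu: Y \to X$ and write $\bb\O_Y = \O_Y(-\sum b_iE_i)$ and $K_Y = \mu^*K_X + \sum a_iE_i$. For a subvariety $V \subset Z(\bb)$, the log canonical threshold at the generic point of $V$ is
$$\lct_V(\bb) = \min\Big\{ \frac{a_i+1}{b_i} \ \Big| \ b_i > 0,\ V \subset \mu(E_i) \Big\}.$$
In particular $\lct_y(\bb) \leq \lct_V(\bb)$ for every point $y \in V$.

\begin{theorem} \label{th-lct}
Let $T \subset X$ be a smooth subvariety of dimension $h \geq 1$, and let $y$ be an isolated point of $T \cap Z(\bb)$. Then:
\begin{itemize}
\item[(a)] $\lct_y(\bb\O_T) \leq \lct_y(\bb)$.
\item[(b)] The Hilbert--Samuel multiplicity satisfies $e(\bb\O_{T,y}) \geq \big(h/\lct_y(\bb\O_T)\big)^h$.
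\end{itemize}
\end{theorem}
Part (a) follows from the restriction theorem for multiplier ideals \cite[Section 9.5.A]{Laz}, and part (b) is the main result of \cite{dFEM}.

We use the Kawamata--Viehweg vanishing theorem in the following form \cite[Theorem 9.1.18]{Laz}. Let $N$ be an integral divisor on a smooth projective variety $Y$, and let $B$ be a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$. If $N - K_Y - B$ is ample, then $H^q(Y,N) = 0$ for $q>0$.

\subsection{Base locus thresholds}
Fix an ample line bundle $L$ and a point $x \in X$.

\begin{definition}
For a subvariety $V \subset X$ of positive dimension, not necessarily containing $x$, put
$$\lambda(V) = \inf\Big\{ \frac{j}{\ord_x(f)} \ \Big| \ j \geq 1,\ f \in H^0(X,jL),\ f_{|V} \neq 0,\ f(x) = 0 \Big\}.$$
For $1 \leq d \leq n$ put $\lambda_d = \sup\{\lambda(V) \mid \dim(V) = d\}$.
\end{definition}
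Each $\lambda(V)$ is finite because $L$ is ample. For the moment we allow $\lambda_d = \infty$.

\begin{lemma} \label{lem-basic}
We have $\lambda_1 \geq \lambda_2 \geq \cdots \geq \lambda_n$. Moreover $\lambda_n \leq 1$ and $1/\eps(L,x) \leq \lambda_1$.
\end{lemma}
\begin{proof}
If $W \subset V$ then $\lambda(W) \geq \lambda(V)$, which gives the first claim. Vanishing to order $k$ at $x$ imposes at most $\binom{k+n-1}{n} \sim k^n/n!$ conditions, while $h^0(jL) \sim j^nL^n/n!$. Hence $\lambda_n \leq (L^n)^{-1/n} \leq 1$. Finally, let $C$ be a curve through $x$. If $f \in H^0(X,jL)$ does not vanish identically on $C$, then $j(L \cdot C) \geq \ord_x(f) \mult_x C$. So $\mult_x C/(L \cdot C) \leq \lambda(C)$.
\end{proof}

Let $\beta$ be the blowup of $X$ at $x$, with exceptional divisor $E$. For $\lambda > 0$ define the \emph{volume defect}
$$D(\lambda) = \lambda^n L^n - \vol(\lambda\beta^*L - E).$$
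The same count of conditions, together with continuity, shows that
\begin{equation} \label{equ-defect}
0 \leq D(\lambda) \leq 1.
\end{equation}

\section{Bounding base loci in stages} \label{sec-stages}
From now on $(X,L)$ has canonical slope at most $\tau$, where $\tau \geq 1$. The goal of this section is the following bound for all the thresholds.

\begin{theorem} \label{th-stages}
There is an effective constant $C_n$ such that $\lambda_d \leq C_n \tau^{(n-d)/n}$ for $1 \leq d \leq n$.
\end{theorem}

We deduce it from the next lemma, which compares two consecutive dimensions. The lemma depends on Lemma \ref{lem-key} from the appendix.

\begin{lemma} \label{lem-stages}
Let $V \subset X$ be a subvariety of dimension $d$, where $1 \leq d \leq n-1$. Put $h = n-d$ and $\ell = \lambda(V)$, and suppose that $\ell > \lambda_{d+1}$. Then:
$$(\ell - \lambda_{d+1})^n \, (L^d \cdot V) \leq \binom{n-1}{h} \Big( \frac{\tau + d + 1 + n\ell}{h} \Big)^h.$$
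\end{lemma}
\begin{proof}
Write $a = \lambda_{d+1}$ and $\Theta = \tau + d + 1 + n\ell$. Fix a rational number $\lambda$ with $a < \lambda < \ell$. For each positive integer $k$ with $k\lambda \in \Z$, let $\bb_k \subset \O_X$ be the base ideal of
$$\Lambda_k = H^0(X, \O_X(k\lambda L) \otimes \mm_x^k) \subset H^0(X, k\lambda L).$$

\emph{Step 1: the base locus.} Since $\lambda < \ell$, every section in $\Lambda_k$ vanishes on $V$. We have $Z(\bb_{kk'}) \subset Z(\bb_k)$, so for sufficiently divisible $k$ the set $Z(\bb_k)$ equals the intersection $Z$ of all these zero sets.

We claim that $\dim(Z) \leq d$. Let $W$ be a subvariety of dimension $d+1$. As $\lambda(W) \leq a < \lambda$, there is $f \in H^0(X,jL)$ with $f_{|W} \neq 0$ and $j < \lambda m$, where $m = \ord_x(f)$. For sufficiently divisible $q$, choose a section $g$ of $q(\lambda m - j)L$ with $g_{|W} \neq 0$. Then $f^qg \in \Lambda_{qm}$ does not vanish on $W$. Hence $W \not\subset Z$, which proves the claim. The section $f$ also shows that
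$$\lambda\beta^*L - E = \big(\tfrac{j}{m}\beta^*L - E\big) + \big(\lambda - \tfrac{j}{m}\big)\beta^*L$$
is big.

Now let $k$ be sufficiently divisible and put $\bb = \bb_k$. Then $V$ is an irreducible component of $Z(\bb)$. Let $c = \lct_V(\bb)$. Lemma \ref{lem-key}, applied with $p = k\lambda$, gives $\ell(ck - n) \leq \tau + ck\lambda + d + 1$. Equivalently,
\begin{equation} \label{equ-lct}
\frac{1}{c} \geq \frac{k(\ell - \lambda)}{\Theta}.
\end{equation}

\emph{Step 2: the degree of the free part.} Let $\mu: Y \to X$ be a log resolution of $\bb$ which factors through $\beta$. Write $\bb\O_Y = \O_Y(-F)$, so that $M = k\lambda\mu^*L - F$ is free. Choose $r$ with $rL$ very ample, and let $T$ be the intersection of $d$ general members of $|rL|$. By Bertini's theorem, $T$ and $\mu^{-1}(T)$ are smooth of dimension $h$ and $\mu^{-1}(T) \to T$ is birational. The set $T \cap Z$ is finite, and it contains $r^d(L^d \cdot V)$ distinct points of $V$.

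The restriction of $F$ to $\mu^{-1}(T)$ lies over this finite set. The intersection-theoretic description of multiplicity \cite[Section 4.3]{Fulton} therefore gives
$$M^h \cdot (rL)^d = (k\lambda L)^h \cdot (rL)^d - \sum_{y \in T \cap Z} e(\bb\O_{T,y}).$$
For $y \in T \cap V$, Theorem \ref{th-lct} shows that $e(\bb\O_{T,y}) \geq (h/c)^h$. Put $P = M/k$. Dividing by $k^hr^d$ and using \eqref{equ-lct}, we get
$$P^h \cdot L^d \leq \lambda^h L^n - (L^d \cdot V)\Big(\frac{h(\ell-\lambda)}{\Theta}\Big)^h.$$
The classes $P$ and $\mu^*L$ are nef and $\lambda\mu^*L - P$ is effective. So $P^{i+1} \cdot L^{n-i-1} \leq \lambda P^i \cdot L^{n-i}$ for $0 \leq i<n$. Applying this $d-1$ times yields
\begin{equation} \label{equ-degree}
P^{n-1} \cdot L \leq \lambda^{n-1}L^n - \varphi(\lambda), \quad \text{where} \quad
\varphi(\lambda) = (L^d \cdot V)\,\lambda^{d-1}\Big(\frac{h(\ell-\lambda)}{\Theta}\Big)^h.
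\end{equation}

\emph{Step 3: the growth of the defect.} Let $t$ be rational with $0 < t < \lambda$. The pullback of $\lambda\beta^*L - E$ to $Y$ is the sum of $P$ and an effective $\Q$-divisor. By Theorem \ref{th-volume}(a) and \eqref{equ-degree},
$$\vol((\lambda - t)\beta^*L - E) \geq \vol(P - t\mu^*L) \geq P^n - nt\big(\lambda^{n-1}L^n - \varphi(\lambda)\big).$$
By Theorem \ref{th-volume}(b) we can choose $k$ so that $P^n$ is arbitrarily close to $\vol(\lambda\beta^*L - E)$. It follows that
$$D(\lambda) - D(\lambda - t) \geq nt\,\varphi(\lambda) + \big(\lambda^n - (\lambda-t)^n - nt\lambda^{n-1}\big)L^n.$$
The last term is $O(t^2)$, uniformly for $\lambda \in (a,\ell)$.

Take rational numbers $a < a' < \ell' < \ell$. Sum the last inequality over a subdivision of $[a',\ell']$ into equal parts, and let the number of parts tend to infinity. In view of \eqref{equ-defect} we obtain $1 \geq n\int_{a'}^{\ell'}\varphi(\lambda)\,d\lambda$. Now let $a' \to a$ and $\ell' \to \ell$, and use $\lambda \geq \lambda - a$. This gives
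\begin{align*}
1 &\geq n\,(L^d \cdot V)\Big(\frac{h}{\Theta}\Big)^h \int_a^\ell (\lambda-a)^{d-1}(\ell-\lambda)^h\,d\lambda \\
&= (L^d \cdot V)\Big(\frac{h}{\Theta}\Big)^h (\ell-a)^n\,\frac{(d-1)!\,h!}{(n-1)!},
\end{align*}
which is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-stages}]
We use descending induction on $d$. The case $d=n$ is in Lemma \ref{lem-basic}. Let $V$ have dimension $d<n$, and put $h = n-d$ and $\ell = \lambda(V)$. If $\ell \leq 2\lambda_{d+1}$, the induction hypothesis gives the required bound for $\ell$.

Otherwise $\ell - \lambda_{d+1} > \ell/2$. We have $L^d \cdot V \geq 1$ and $\tau + d + 1 + n\ell \leq (2n+1)\max\{\tau,\ell\}$. So Lemma \ref{lem-stages} gives
$$\ell^n \leq B \max\{\tau,\ell\}^h, \quad \text{where } B = 4^n(2n+1)^n.$$
If $\ell \leq \tau$, then $\ell \leq B^{1/n}\tau^{h/n}$. If $\ell > \tau$, then $\ell^d \leq B$. In both cases $\ell \leq B\tau^{h/n}$. Taking the supremum over $V$ completes the induction.
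\end{proof}

\section{Deformations of cones over monomial curves} \label{sec-examples}
Fix integers $n \geq 2$ and $s \geq 2$. Grade the ring $\C[x_0, \ldots, x_{n-1}, y_1, \ldots, y_n]$ by
$$\deg(x_j) = 1, \qquad \deg(y_i) = w_i = s^{n-i}(s+1)^{i-1}.$$
Note that $\gcd(w_1, \ldots, w_n) = 1$. For $1 \leq i \leq n-1$, the binomial $Q_i = y_i^{s+1} - y_{i+1}^s$ is homogeneous of degree $m_i = (s+1)w_i = sw_{i+1}$.

\begin{lemma} \label{lem-monomial}
The common zero set of the $Q_i$ in $\C^n$ is the curve $\{(t^{w_1}, \ldots, t^{w_n}) \mid t \in \C\}$. The differentials $dQ_i$ are linearly independent at every point of this curve other than the origin.
\end{lemma}
\begin{proof}
If one coordinate of a common zero vanishes, then all of them do. Inside the torus, the $Q_i$ define a subgroup. Its exponent matrix has rows $(\ldots, 0, s+1, -s, 0, \ldots)$, and the maximal minors of this matrix are $\pm w_1, \ldots, \pm w_n$. These are nonzero and have no common factor. So the differentials are independent and the subgroup is a connected one-dimensional torus. It contains the given curve minus the origin, and hence equals it.
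\end{proof}

Choose homogeneous polynomials $G_{ij}$ of degree $m_i - 1$, for $1 \leq i,j \leq n-1$, and put
$$F_i = Q_i + \sum_{j=1}^{n-1} x_jG_{ij}.$$
Let $R$ be the quotient of the polynomial ring by $(F_1, \ldots, F_{n-1})$, and let $\hat X \subset \C^{2n}$ be its spectrum. We call the choice of the $G_{ij}$ \emph{admissible} if the $dF_i$ are linearly independent at every point of $\hat X \setminus \{0\}$.

\begin{lemma} \label{lem-admissible}
A general choice of the $G_{ij}$ is admissible.
\end{lemma}
\begin{proof}
Consider first the open set where $x_j \neq 0$ for some $j \geq 1$. We can add an arbitrary multiple of $x_j^{m_i}$ to $F_i$, independently for each $i$. So the assertion on this open set follows from generic smoothness.

Next take a nonzero point of $\hat X$ with $x_1 = \cdots = x_{n-1} = 0$. If $y \neq 0$, then the matrix $(\partial F_i/\partial y_j) = (\partial Q_i/\partial y_j)$ has rank $n-1$ by Lemma \ref{lem-monomial}. If $y = 0$, then $x_0 \neq 0$ and $\partial F_i/\partial x_j = g_{ij}x_0^{m_i-1}$ for $j \geq 1$, where $g_{ij}$ is the coefficient of $x_0^{m_i-1}$ in $G_{ij}$. A general matrix $(g_{ij})$ is invertible.
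\end{proof}

\begin{prop} \label{prop-examples}
For an admissible choice, put $X = \Proj(R)$, $L = \O_X(1)$ and $x = (1:0:\cdots:0)$. Then $X$ is a smooth projective variety of dimension $n$, the sheaf $L$ is an ample line bundle, and:
\begin{itemize}
\item[(a)] $L^n = 1$ and $K_X = \kappa L$, where $\kappa = (s-1)(s+1)^n - s^{n+1} - n$.
\item[(b)] $\eps(L,x) = 1/s^{n-1}$.
\item[(c)] The linear system $|(\kappa+n)L|$ has a base point.
\item[(d)] If $n \geq 3$ then $\Pic(X) = \Z L$.
\end{itemize}
\end{prop}
\begin{proof}
The graded ring $R$ is a complete intersection of dimension $n+1 \geq 3$ which is regular away from the vertex. Hence it is a normal domain. At a nonzero point of $\hat X$, either some $x_j$ is nonzero or all the $y_i$ are nonzero. So $\G_m$ acts freely on $\hat X \setminus \{0\}$. It follows that $X$ is smooth and irreducible, that $L$ is invertible and ample, and that $H^0(X,jL) = R_j$.

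(a) The degree and adjunction formulas for weighted complete intersections \cite{Dolgachev} give
$$L^n = \frac{\prod m_i}{\prod w_i} = \frac{(s+1)^{n-1}}{w_n} = 1, \qquad \kappa = \sum m_i - \sum w_i - n.$$
Now use $\sum w_i = (s+1)^n - s^n$ and $\sum m_i = s(\sum w_i - w_1)$.

(b) By Lemma \ref{lem-monomial}, the set $C = X \cap \{x_1 = \cdots = x_{n-1} = 0\}$ is the birational image of $\P^1$ under
$$(u:t) \mapsto (u:0:\cdots:0:t^{w_1}:\cdots:t^{w_n}).$$
The pullback of $L$ is $\O_{\P^1}(1)$. So $L \cdot C = 1$, while $\mult_x C = \min_i w_i = s^{n-1}$. On any other curve $C'$ through $x$, one of the sections $x_1, \ldots, x_{n-1}$ of $L$ is not identically zero. This section vanishes at $x$, so $L \cdot C' \geq \mult_x C'$.

(c) The ring $\C[y]/(Q_1, \ldots, Q_{n-1})$ is a generically reduced complete intersection, so it is reduced. By Lemma \ref{lem-monomial} it is the algebra of the numerical semigroup generated by the $w_i$. Its Hilbert series $\prod(1-t^{m_i})/\prod(1-t^{w_i})$ has degree $\kappa+n$ as a rational function. Thus $\kappa+n$ is the largest gap of the semigroup. Consequently every monomial of degree $\kappa+n$ involves some $x_j$, and so vanishes at the point of $C$ with $u=0$.

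(d) A local complete intersection which is factorial in codimension at most $3$ is factorial \cite[Expos\'e XI, Corollaire 3.14]{SGA2}. For $n \geq 3$ this applies to $R$ at the vertex. By the graded Nakayama lemma, every homogeneous prime of height one in $R$ is then principal. So every prime divisor of $X$ is linearly equivalent to a multiple of $L$.
\end{proof}

\section{Surface case} \label{sec-surface}
For $n=2$ the argument in Proposition \ref{prop-examples}(d) does not apply. We use instead an explicit equation with many symmetries. Put $m = s(s+1)$ and
$$F = y_1^{s+1} - y_2^s + x_1(x_0^{m-1} - x_1^{m-1}).$$
The binary form $x_1(x_0^{m-1} - x_1^{m-1})$ has distinct roots, so this choice is admissible. Let $X \subset \P(1,1,s,s+1)$ be the corresponding surface.

\begin{prop} \label{prop-surface}
If $s \not\equiv 2 \pmod 5$ then $\Pic(X) = \Z L$.
\end{prop}
\begin{proof}
The complement of the irreducible curve $C = \{x_1 = 0\}$ is the affine surface
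$$U = \{ y_1^{p_1} - y_2^{p_2} + x_0^{p_3} = 1 \} \subset \C^3, \qquad (p_1,p_2,p_3) = (s+1,\ s,\ m-1).$$
The $p_\nu$ are pairwise coprime. Let $\Gamma$ be the product of the three groups of $p_\nu$-th roots of unity. It acts on $X$ by scaling $y_1$, $y_2$ and $x_0$, and we write its characters as triples $(i_1,i_2,i_3)$.

By Pham's theorem (\cite{Pham}, \cite[Section 9]{Milnor}), $U$ is simply connected, and $H^2(U,\C)$ is the sum of the characters with $0 < i_\nu < p_\nu$ for all $\nu$, each with multiplicity one. In particular $X$ is simply connected, so $\Pic(X)$ is a sublattice of $H^2(X,\Z)$. The kernel of $H^2(X,\C) \to H^2(U,\C)$ is spanned by the class of $C$, which is $L$. Hence the invariant part of $H^2(X,\C)$ is $\C L$. Every other character of $H^2(X,\C)$ has multiplicity one and has all three components nontrivial.

Suppose that a nontrivial character occurs in $\Pic(X) \otimes \C$. Let $q_\nu \geq 2$ be the order of its $\nu$-th component. The representation $\Pic(X) \otimes \C$ is defined over $\Q$, so it contains all the Galois conjugates of this character. By the Chinese remainder theorem, one of them is $(i_1,i_2,i_3)$ with $i_\nu = p_\nu/q_\nu$.

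The number $p_3 = s^2+s-1$ is prime to $2$ and $3$, and it is prime to $5$ because $s \not\equiv 2 \pmod 5$. Thus $q_3 \geq 7$. Since $q_1$ and $q_2$ are coprime, we get
$$\sum_\nu \frac{i_\nu}{p_\nu} = \sum_\nu \frac{1}{q_\nu} \leq \frac12 + \frac13 + \frac17 < 1.$$
Multiplying by $m$ gives $si_1 + (s+1)i_2 + i_3 \leq m-1$. This says that the monomial $y_1^{i_1-1}y_2^{i_2-1}x_0^{i_3-1}$ has degree at most $m - 2s - 3 = \kappa$. By adjunction, the nonzero form
$$y_1^{i_1-1}y_2^{i_2-1}x_0^{i_3-1}\ \mathrm{Res}_U \frac{dy_1 \wedge dy_2 \wedge dx_0}{F_{|x_1 = 1}}$$
extends to a holomorphic $2$-form on $X$. Its character is $(i_1,i_2,i_3)$. So the eigenline of this character has Hodge type $(2,0)$ and cannot lie in $\Pic(X) \otimes \C$, a contradiction.

Hence $\Pic(X)$ has rank one. It is generated by $L$ because $L^2=1$.
\end{proof}

We end the section with the example which answers the question in \cite[Section 4]{Szemberg}.

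\begin{prop} \label{prop-minimal}
For every $s \geq 5$ there are a smooth surface $S$ with $K_S$ very ample, an ample line bundle $L$ and a point $x \in S$ such that $K_S^2 = (s-2)(5s-4)$ and
$$\eps(L,x) \leq \frac1s < \frac{1}{2 + (K_S^2)^{1/4}}.$$
\end{prop}
\begin{proof}
We begin as in Miranda's construction. Take an integral plane curve of degree $s+1$ with a point of multiplicity $s$, and a general pencil containing it. The non-integral curves have codimension at least $2$ among all curves of this degree, so every member of the pencil is integral. The total space of the pencil is a smooth surface of bidegree $(s+1,1)$ in $\P^2 \times \P^1$.

Pull this surface back by a map $\P^1 \to \P^1$ of degree $3$ which is branched only over smooth fibers. We obtain a smooth surface $S$ of bidegree $(s+1,3)$. Its canonical bundle $\O(s-2,1)$ is very ample, and
$$K_S^2 = 3(s-2)^2 + 2(s-2)(s+1) = (s-2)(5s-4).$$
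A base point of the pencil gives a section $\Sigma$ of $S \to \P^1$ with $\Sigma^2 = -3$. Let $\Phi$ be the class of a fiber and put $L = \Sigma + 4\Phi$. Then $L \cdot \Sigma = L \cdot \Phi = 1$ and $L^2 = 5$. All fibers are integral, so $L$ is ample by Nakai's criterion. Some fiber has a point $x$ of multiplicity $s$, whence $\eps(L,x) \leq 1/s$. The strict inequality amounts to $(s-2)^3 > 5s-4$, which holds for $s \geq 5$.
\end{proof}

\section{The optimal bound and its consequences} \label{sec-optimal}
We now assemble the results of the previous sections. All implied constants depend only on $n$.

\begin{proof}[Proof of Theorem \ref{th-intro-main}]
Let $C \subset X$ be a curve. We claim that
$$\lambda(C) \leq \lambda_2 + \Big(\frac{\tau + 2 + n\lambda_1}{n-1}\Big)^{\frac{n-1}{n}}.$$
This is clear if $\lambda(C) \leq \lambda_2$. Otherwise it follows from Lemma \ref{lem-stages} with $d=1$, since $L \cdot C \geq 1$ and the binomial coefficient equals $1$. Take the supremum over $C$ and use the concavity of $u \mapsto u^{(n-1)/n}$. We get
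$$\lambda_1 \leq \Big(\frac{\tau}{n-1}\Big)^{\frac{n-1}{n}} + \lambda_2 + \Big(\frac{\tau}{n-1}\Big)^{-\frac1n}\,\frac{2+n\lambda_1}{n}.$$
By Theorem \ref{th-stages} we have $\lambda_2 = O(\tau^{(n-2)/n})$ and $\lambda_1 = O(\tau^{(n-1)/n})$. So the last two terms are $O(\tau^{(n-2)/n})$. Finally $1/\eps(L,x) \leq \lambda_1$ by Lemma \ref{lem-basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-intro-examples}]
For $n \geq 3$, combine Lemma \ref{lem-admissible} and Proposition \ref{prop-examples}. For $n=2$, use the surface of Section \ref{sec-surface} together with Propositions \ref{prop-examples} and \ref{prop-surface}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro-sharp}]
The upper bound is Theorem \ref{th-intro-main}. For large $\tau$, let $s$ be the largest integer with $s \not\equiv 2 \pmod 5$ for which the number $\kappa$ in Theorem \ref{th-intro-examples} is at most $\tau$. Since $\kappa = (n-1)s^n + O(s^{n-1})$, we have $s = (\tau/(n-1))^{1/n} + O(1)$. The corresponding example has canonical slope at most $\tau$, Picard group $\Z L$, and
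$$\frac{1}{\eps(L,x)} = s^{n-1} = \Big(\frac{\tau}{n-1}\Big)^{\frac{n-1}{n}} + O\big(\tau^{\frac{n-2}{n}}\big). \qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro-rank-one}]
We have $K_X \equiv tL$ with $t = (K_X^n/L^n)^{1/n}$. So Theorem \ref{th-intro-main} applies with $\tau = (K_X^n)^{1/n} \geq 1$. The examples of Theorem \ref{th-intro-examples} have $K_X^n = \kappa^n$, and they show that the first term is optimal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-intro-very-ample}]
For $j > \tau$, the line bundle $A = jL - K_X = (j-\tau)L + (\tau L - K_X)$ is ample, and $\eps(A,x) \geq (j-\tau)\,\eps(L,x)$. Put $B_n = 2n(A_n+2)$. If $j \geq \tau + B_n\tau^{(n-1)/n}$, then Theorem \ref{th-intro-main} gives $\eps(A,x) > 2n$ for every $x$. By Demailly's criterion \cite[Proposition 5.1.19]{Laz}, this implies that $K_X + A = jL$ is very ample. The last assertion follows from Proposition \ref{prop-examples}(c), where we can take $\tau = \kappa$ arbitrarily large.
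\end{proof}

\section{Appendix: A lemma on log canonical thresholds of base ideals} \label{sec-appendix}
It remains to prove the lemma used in Step 1 of Lemma \ref{lem-stages}. This is the only place in the proof of Theorem \ref{th-intro-main} where the canonical class enters. As before, $(X,L)$ has canonical slope at most $\tau$, where $\tau \geq 1$.

\begin{lemma} \label{lem-key}
Let $p$ and $k$ be positive integers. Let $\bb \subset \O_X$ be the base ideal of a nonzero space of sections of $pL$, and let $V$ be a subvariety of dimension $d \geq 1$. Suppose that:
\begin{itemize}
\item[(i)] $\bb \subset \mm_x^k$.
\item[(ii)] $V$ is an irreducible component of $Z(\bb)$.
\end{itemize}
Then the number $c = \lct_V(\bb)$ satisfies
$$\lambda(V)\,(ck - n) \leq \tau + cp + d + 1.$$
\end{lemma}
\begin{proof}
Let $\mu: Y \to X$ be a log resolution of $\bb$ obtained by blowing up smooth centers over $Z(\bb)$, the first center being $x$. Let the $E_i$ be the components of $\mu^{-1}(Z(\bb))$, and write
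$$\bb\O_Y = \O_Y\Big(-\sum b_iE_i\Big), \qquad K_Y = \mu^*K_X + \sum a_iE_i.$$
Here $b_i \geq 1$ and $a_i \geq 0$, and $a_i = 0$ unless $E_i$ is exceptional. The divisor $M = p\mu^*L - \sum b_iE_i$ is free. Let $I$ be the set of indices $i$ with $V \subset \mu(E_i)$. By (ii) we have $\mu(E_i) = V$ for $i \in I$, and by definition $c = \min_{i \in I}(a_i+1)/b_i$.

Put $j_0 = \lfloor \tau + cp \rfloor + 1$, and fix a rational number $\eta > 0$ with $j_0 - cp - \eta \geq \tau$. There are arbitrarily small rational numbers $\delta_i \in (0,1)$ such that $\eta\mu^*L - \sum \delta_iE_i$ is ample. Ampleness is an open condition, so we may also assume that the numbers $(a_i+1-\delta_i)/b_i$, for $i \in I$, are distinct. Let $c'$ be the smallest of them, attained at $i=0$, say. Then $0 < c' < c$ and $c - c' \leq \max_i \delta_i$. Define
$$\Delta = \sum (c'b_i + \delta_i)E_i, \qquad N = \sum a_iE_i - \lfloor \Delta \rfloor + E_0.$$
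The coefficient of $E_0$ in $\Delta$ is the integer $a_0+1$. So $E_0$ occurs neither in $N$ nor in the fractional part $\{\Delta\}$. For every other $i \in I$, the coefficient of $E_i$ in $\Delta$ is less than $a_i+1$, so its coefficient in $N$ is nonnegative. The positive part of $N$ is $\mu$-exceptional.

For every integer $j \geq j_0$, the class
$$j\mu^*L + N - E_0 - K_Y - \{\Delta\} = \mu^*\big((j - c'p - \eta)L - K_X\big) + c'M + \Big(\eta\mu^*L - \sum\delta_iE_i\Big)$$
is the sum of two nef classes and an ample class. Apply the Kawamata--Viehweg theorem on $Y$ and, using adjunction, on $E_0$. We find that the restriction map
\begin{equation} \label{equ-restriction}
H^0(Y, j\mu^*L + N) \to H^0\big(E_0, (j\mu^*L + N)_{|E_0}\big)
\end{equation}
is surjective, and that its target has dimension $\chi(j) = \chi\big(E_0, (j\mu^*L + N)_{|E_0}\big)$.

Since $\mu(E_0) = V$, the function $\chi(j)$ is a polynomial of degree at most $d$. We claim that it is not the zero polynomial. Indeed, over a neighborhood of the generic point of $V$ the divisor $N$ is effective and does not contain $E_0$. So the coherent sheaf $\mu_*\O_{E_0}(N)$ is nonzero, and its twist by $jL$ has sections for large $j$. This proves the claim. Therefore $\chi(j) \neq 0$ for some integer $j$ with
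$$j_0 \leq j \leq j_0 + d \leq \tau + cp + d + 1.$$

For this $j$, the surjectivity of \eqref{equ-restriction} gives a section of $j\mu^*L + N$ which is not identically zero on $E_0$. As the positive part of $N$ is exceptional, it comes from a section $f \in H^0(X,jL)$ with $\mathrm{div}(\mu^*f) + N \geq 0$. Since $E_0$ does not occur in $N$, we have $\ord_{E_0}(f) = 0$, that is, $f_{|V} \neq 0$.

Finally, let $E_i$ be the strict transform of the exceptional divisor of the blowup of $x$. It differs from $E_0$ because $d \geq 1$. It has $a_i = n-1$, and $b_i \geq k$ by (i). Hence
$$\ord_x(f) \geq \lfloor c'k \rfloor - (n-1) > c'k - n.$$
By the definition of $\lambda(V)$ we conclude that
$$\lambda(V)(c'k - n) \leq \lambda(V)\ord_x(f) \leq j \leq \tau + cp + d + 1.$$
Letting the $\delta_i$ tend to $0$, so that $c' \to c$, proves the lemma.
\end{proof}

\end{document}
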